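\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}

\title[Automorphisms moving families of points]{Automorphisms of affine space moving families of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbf k}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\id}{id}

\begin{document}

\begin{abstract}
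We prove a non-linear version of the Quillen--Suslin theorem: over an infinite field, finitely many polynomial maps $\A^d\to\A^m$, $m\ge2$, with disjoint graphs can be made constant by a polynomial family of automorphisms of $\A^m$. Over any smooth affine base, families of distinct points are classified up to ambient isotopy by their motivic homotopy class. We also show that a nodal union of straight lines in $\A^3$ over $\overline{\mathbb Q}$ is determined, up to automorphisms of $\A^3$, by its isomorphism class.
\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be an infinite field and let $m\ge 2$. Blanc and Stampfli \cite{BS15} proved that a plane curve has an algebraic stabiliser in $\Aut(\A^2)$, unless it is equivalent to a \emph{fence}, i.e.\ to a union of parallel lines. As they point out, finite sets behave in the opposite way: their stabilisers are huge, and $\Aut(\A^m)$ is $n$-transitive on $\A^m(\K)$ for each $n$. This article studies the stabiliser of a finite set in families, and determines what remains of transitivity when the points depend on parameters.

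We denote by $\Conf_n(\A^m)$ the variety of $n$-tuples of distinct points of $\A^m$. A morphism $W\to\Conf_n(\A^m)$ consists of $n$ maps $W\to\A^m$ with disjoint graphs. The group of automorphisms of $W\times\A^m$ over $W$ acts on these morphisms.

\begin{thm}\label{Thm:QS}
Let $p_1,\dots,p_n\colon\A^d\to\A^m$ be polynomial maps with pairwise disjoint graphs. There is an automorphism of $\A^d\times\A^m$ over $\A^d$ which sends each of them onto a constant map.
\end{thm}

In particular, finitely many disjoint affine subspaces of the same dimension can always be made parallel by an automorphism, since they are graphs over a general linear projection. For instance, every configuration of skew lines in $\mathbb R^3$ or $\mathbb C^3$ is equivalent to a fence.

For $n=2$, Theorem~\ref{Thm:QS} follows from the theorem of Quillen and Suslin \cite{Qui76,Sus76}, applied to the unimodular row $p_1-p_2$. For $m\ge3$, their method adapts without much trouble. The essential case is $m=2$, where the graphs have codimension two and can braid around each other.

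Over other bases there are obstructions, and we identify all of them. Two morphisms $\p,\q\colon W\to\Conf_n(\A^m)$ are \emph{isotopic} if $\q=g(1)\p$ for some automorphism $g(S)$ of $W\times\A^1\times\A^m$ over $W\times\A^1$ with $g(0)=\id$. We write $[\,\cdot\,,\cdot\,]_{\A^1}$ for the morphisms in the homotopy category of Morel and Voevodsky \cite{MV99}.

\begin{thm}\label{Thm:Oka}
Let $W$ be a smooth affine $\K$-variety. Then the following hold:
\begin{enumerate}[$i)$]
\item Every morphism $\p\colon W\times\A^1\to\Conf_n(\A^m)$ has the form $\p(S)=g(S)\p(0)$, where $g$ is an automorphism of $W\times\A^1\times\A^m$ over $W\times\A^1$ with $g(0)=\id$.
\item The natural map
\[
\{\text{morphisms }W\to\Conf_n(\A^m)\}/\text{isotopy}\ \longrightarrow\ [W,\Conf_n(\A^m)]_{\A^1}
\]
is bijective. Moreover, $\Conf_n(\A^m)$ is $\A^1$-naive in the sense of \cite{AHW18}.
\end{enumerate}
\end{thm}

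Theorem~\ref{Thm:Oka} is an algebraic counterpart, for affine space, of the Oka principle of Kutzschebauch and Ramos-Peon \cite{KR17}, whose automorphisms are holomorphic. For algebraic transitivity without parameters, see \cite{AFKKZ13}. Morel \cite{Mor12} and Asok, Hoyois and Wendt \cite{AHW18} proved $\A^1$-naivety for homogeneous spaces such as $\A^m\setminus\{0\}$, which corresponds to $n=2$. In our situation the reductive group has to be replaced with $\Aut(\A^m)$. As a consequence, the stabiliser of a finite subset of the plane is related to the motivic pure braid group as in topology (Corollary~\ref{Cor:Braid}).

Our last result is on space curves. An isomorphism between two smooth closed curves in $\A^N$ extends to an automorphism when $N\ge4$ \cite{Kal91,Sri91}. For $N=3$ and $\K=\mathbb R$ this fails because of knots, and Shastri \cite{Sha92} proposed complexified knots as counterexamples over $\mathbb C$. Recently, Frolov and Dorofeev \cite{FD26} rectified his trefoil and a figure-eight knot over $\mathbb C$; see also \cite{WW26}. We treat all polygonal knots and links with algebraic vertices.

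\begin{thm}\label{Thm:Lines}
Let $\Gamma,\Gamma'\subset\A^3_{\overline{\mathbb Q}}$ be finite unions of straight lines, in each of which no three lines are concurrent. Every isomorphism $\Gamma\to\Gamma'$ extends to an automorphism of $\A^3$.
\end{thm}

Take a polygonal link in $\mathbb R^3$ whose vertices are algebraic and in general position. By Theorem~\ref{Thm:Lines}, the union of the complex lines spanned by its edges depends, up to $\Aut(\mathbb C^3)$, only on the number of edges of each component. The proof uses the vanishing of $K_2(\overline{\mathbb Q})$, and we claim nothing for transcendental vertices. It also needs every component to be a graph over one coordinate, so it does not decide whether an arbitrary embedding $\A^1\to\A^3$ is rectifiable.

Section~\ref{Sec:Patch} sets up patching for automorphisms. Section~\ref{Sec:Symb} contains the main new step: we construct Steinberg symbols in the stabiliser of a finite subset of the plane, and prove a Steinberg relation between symbols attached to \emph{different} points. The three theorems are proved in Sections~\ref{Sec:QS}, \ref{Sec:Oka} and~\ref{Sec:Lines}.

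\section{Reminders and complements on patching}\label{Sec:Patch}

All rings are commutative $\K$-algebras, and $\Aut_m(A)$ is the group of $A$-automorphisms of $\A^m_A$. The arguments of this section follow \cite{Qui76} and \cite{BCW77}. We carry them out in a subgroup of $\Aut_m(A)$ whose elements can be approximated, as needed in Section~\ref{Sec:Oka}.

\subsection{Free families}

\begin{defn}
A \emph{free family} is an element $\Psi\in\Aut_m(\K[u_1,\dots,u_r])$, for some $r$, with $\Psi(0)=\id$. We denote by $P(A)$ the set of all $\Psi(w)$, where $\Psi$ is a free family and $w\in A^r$, and we put $\G(A)=\GL_m(A)\cdot P(A)$.
\end{defn}

The set $P(A)$ is a group. It contains the \emph{shears}, which add to one coordinate a polynomial in the others, and hence the translations and the elementary matrices.

Let $\Psi$ be a free family, let $j\ge0$, and let $Z$ be an $m\times m$ matrix of variables. For $N$ large,
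\begin{equation}\label{Eq:Theta}
(s^{-j}Z)\circ\Psi\big(s^{-j}u+(s\det Z)^Nv\big)\circ\Psi(s^{-j}u)^{-1}\circ(s^{-j}Z)^{-1}
\end{equation}
is a free family in the variables $Z,s,u,v$. Indeed, for $N=0$ this automorphism and its inverse are the identity modulo $v$, and their denominators are powers of $s\det Z$.

\begin{lem}\label{Lem:G}
The following hold:
\begin{enumerate}[$i)$]
\item $\G(A)$ is a group, in which $P(A)$ is normal.
\item Let $A$ be a domain, $0\ne s\in A$ and $g\in\G(A_s[S])$. For $N$ large, $g(S+s^NS')g(S)^{-1}\in\G(A[S,S'])$. The same holds with $P$ instead of $\G$.
\item Let $B\to A$ be a homomorphism and let $h\in B$. If $B\to A/h^NA$ is surjective for all $N$, then $P(A_h)=P(A)\cdot P(B_h)$, where the factors stand for their images.
\item If $A$ is a domain, then $\G(A)=\bigcap_{\mathfrak m}\G(A_{\mathfrak m})$, where $\mathfrak m$ runs over the maximal ideals.
\end{enumerate}
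\end{lem}

\begin{proof}
$i)$ Specialise \eqref{Eq:Theta} to $s=1$, $u=0$ and $Z\in\GL_m(A)$.

$ii)$ Write $g=M\Psi(w)$, and denote the substitution $S\mapsto S+s^NS'$ by a prime. Then
\[
g'g^{-1}=(M'M^{-1})\cdot M\Psi(w')\Psi(w)^{-1}M^{-1}.
\]
For $N$ large, the first factor lies in $\GL_m(A[S,S'])$. Write $M=s^{-j}Z$ and $w=s^{-j}u$, with $Z,u$ defined over $A[S]$. As $\det Z$ divides a power of $s$, the second factor is a value of \eqref{Eq:Theta} over $A[S,S']$ for $N$ large.

$iii)$ Given $\Psi(w)$ with $w\in h^{-j}A^r$, choose $w'\in h^{-j}B^r$ such that $w-w'\in h^NA^r$. For $N$ large, $\Psi(w)\Psi(w')^{-1}$ comes from $P(A)$, by \eqref{Eq:Theta}.

$iv)$ An element $g$ of the intersection lies in $\Aut_m(A)$. Put $g^\natural=(dg_0)^{-1}(g-g(0))$. It suffices to show that $g^\natural\in P(A)$. Consider $g_S=S^{-1}g^\natural(S\,\cdot\,)\in\Aut_m(A[S])$, which is the identity at $S=0$ and is $g^\natural$ at $S=1$. If $g=M\Psi(w)$ over $A_s$, then $g^\natural=\Psi^\natural(w)$, and $S^{-1}\Psi^\natural(S\,\cdot\,)$ is a free family. Hence $g_S\in P(A_s[S])$. The elements $r\in A$ with $g_{S+rS'}g_S^{-1}\in P(A[S,S'])$ form an ideal. By $ii)$ it lies in no maximal ideal, so it contains $1$. Now take $S=0$ and $S'=1$.
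\end{proof}

The formula $g^\natural=\Psi^\natural(w)$ also shows that $g\in dg_0\cdot P(A)$ for each $g\in\G(A)$.

\subsection{Patching}\label{Sub:Patch}

A \emph{collection} over $A$ is a finite sequence of points of $A^m$. Given a collection $\p$ over $A$ and an $A$-algebra $B$, we denote by $H(B)$ the stabiliser of $\p$ in $\G(B)$, and put
\[
H^+(B)=\{h(1)\mid h\in H(B[S]),\ h(0)=\id\},\qquad\Pi(B)=H(B)/H^+(B).
\]
The subgroup $H^+(B)$ is normal. For $h\in H(B[S])$, all values $h(b)$, $b\in B$, have the same class in $\Pi(B)$.

\begin{lem}\label{Lem:Pole}
Let $A$ be a domain and let $a,b\in A$ be non-zero and comaximal. Suppose that $g_a\in\G(A_a)$ and $g_b\in\G(A_b)$ satisfy $g_a^{-1}g_b\in H^+(A_{ab})$. Then $g_ah_a\in\G(A)$ for some $h_a\in H^+(A_a)$.
\end{lem}

\begin{proof}
Write $g_a^{-1}g_b=h(1)$ with $h(0)=\id$, and choose $e\in a^NA$ with $1-e\in b^NA$. For $N$ large, Lemma~\ref{Lem:G}\,$ii)$ gives $h_a=h(1)h(e)^{-1}\in H^+(A_a)$ and $h(e)\in H^+(A_b)$. Then $g_ah_a=g_bh(e)^{-1}$ lies in $\G(A)$, by Lemma~\ref{Lem:G}\,$iv)$.
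\end{proof}

\begin{lem}\label{Lem:LocGlob}
Let $R$ be a domain and let $\p$ be a collection over $R[T]$. If $\p\in\G(R_{\mathfrak m}[T])\,\p(0)$ for each maximal ideal $\mathfrak m$, then $\p\in\G(R[T])\,\p(0)$.
\end{lem}

\begin{proof}
The elements $r\in R$ with $\p(T+rS)\in\G(R[T,S])\,\p(T)$ form an ideal. By Lemma~\ref{Lem:G}\,$ii)$, it lies in no maximal ideal.
\end{proof}

\begin{rem}\label{Rem:Aut}
Assertions $ii)$ and $iv)$ of Lemma~\ref{Lem:G} are evident for $\Aut_m$. So Lemma~\ref{Lem:Pole} remains true if $\G$ is replaced with $\Aut_m$ throughout.
\end{rem}

\section{Symbols in the stabiliser of a finite set}\label{Sec:Symb}

In this section $m=2$, the coordinates are $X,Z$, and $B$ is a domain. We fix distinct elements $x_1,\dots,x_n\in\K^*$ and put
\[
\Delta=\{(x_1,0),\dots,(x_n,0)\},\qquad o=(0,0),\qquad\chi=\textstyle\prod_l(X-x_l).
\]
Let $G(B)$ be the pointwise stabiliser of $\Delta$ in $\G(B)$. The groups $H,H^+,\Pi$ are those of \S\ref{Sub:Patch} for the collection $(\Delta,o)$. Each non-empty fibre of the map $G(B)/H^+(B)\to B^2$, $g\mapsto g(o)$, is a principal homogeneous space under $\Pi(B)$, acting on the right. We often use the following observation:
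\begin{equation}\label{Eq:H}\tag{$*$}
\text{if $g\in G(B[S])$ sends $o$ to a point of $B^2$, then $g(0)H^+(B)=g(1)H^+(B)$.}
\end{equation}
For a tuple $w$ and a unit $a$, we write $a_iw$ for the tuple obtained on multiplying the $i$-th entry of $w$ by $a$.

\subsection{Moving one point}

For $s\in B$ and $f\in B[X]$, we define $\nu_s,\eta_{f,s}\in G(B)$ by
\[
\nu_s\colon(X,Z)\mapsto(X,Z+s\chi(X)),\qquad
\eta_{f,s}\colon(X,Y)\mapsto\Big(X+s\prod_l\big(Y+f(x_l)\big),\,Y\Big),
\]
where the second formula uses the coordinates $X$ and $Y=Z-f(X)$. Both are additive in $s$.

Suppose that the values $w_l=f(x_l)$ are units, and let $p=(x,f(x))$ with $x\in B$. The automorphism
\begin{equation}\label{Eq:Sigma}
\eta_{f,\,x/(w_1\cdots w_n)}\circ\nu_{f(0)/\chi(0)}
\end{equation}
moves $o$ vertically to the graph of $f$, and then along this graph to $p$. Two polynomials giving the same $w$ and $p$ are joined by a line of such polynomials. By \eqref{Eq:H}, the class of \eqref{Eq:Sigma} modulo $H^+(B)$ thus depends only on $w$ and $p$. We denote it by $\sigma_w(p)$.

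If $\chi(x)$ is a unit, then $\sigma_w(p)$ is defined for all $w\in(B^*)^n$ and all $p=(x,z)$, by interpolation. Moreover $\nu_s\sigma_w(p)=\sigma_w(\nu_s(p))$, again by \eqref{Eq:H}. Therefore
\[
\varphi(x;w,w')=\sigma_w(p)^{-1}\sigma_{w'}(p)\in\Pi(B)
\]
does not depend on $z$.

\subsection{Symbols}

The Steinberg group $\St_2(B)$ has generators $e_{12}(s)$ and $e_{21}(s)$, additive in $s\in B$, subject to
\[
\omega_{ij}(u)e_{ij}(s)\omega_{ij}(u)^{-1}=e_{ji}(-s/u^2),\quad\text{where }\omega_{ij}(u)=e_{ij}(u)e_{ji}(-1/u)e_{ij}(u),\ u\in B^*.
\]
Put $\omega=\omega_{12}$, $d(u)=\omega(u)\omega(-1)$ and $\{u,v\}=d(u)d(v)d(uv)^{-1}$. The elements $d(u)$ normalise $e_{12}(B)$. The symbols $\{u,v\}$ are central and map to $1$ in $\SL_2(B)$. They satisfy the classical relations (see for instance \cite[Appendix]{Hut22})
\begin{gather}
\{u,1\}=1,\qquad\{u,v\}=\{v^{-1},u\},\qquad\frac{\{au,v\}}{\{u,v\}}=\frac{\{a,uv\}}{\{a,u\}},\label{Eq:Rel}\\
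\{a,bv\}=\{a,v\}\quad\text{if }a+b=1,\label{Eq:St}
\end{gather}
where all entries are units. We denote by $\mathcal S(B)$ the group that they generate.

\begin{prop}\label{Prop:Symb}
For $1\le i\le n$ and $w\in(B^*)^n$, there is a homomorphism $\mathcal S(B)\to\Pi(B)$, written $\{u,v\}\mapsto\gamma_i(u,v,w)$, which is functorial in $B$ and independent of $w_i$, with the following property. If $a$ and $\chi(x)$ are units, then $\varphi(x;w,a_iw)$ is equal to
\begin{equation}\label{Eq:Phi}
\varphi_i(x;w,a):=\gamma_i(a,-x_iw_i,w)\,\gamma_i\big(a,(x-x_i)w_i,w\big)^{-1}.
\end{equation}
\end{prop}

Note that $\varphi_i(x;w,a)$ is defined as soon as $x-x_i$ is a unit, and that $\varphi_i(0;w,a)=1$. Taking $w_i=-1/x_i$, we see that each $\gamma_i(a,v,w)^{-1}$ has the form $\varphi_i(x;w,a)$.

\begin{proof}
Let $Q=\prod_{l\ne i}\frac{X-x_l}{x_i-x_l}$. Let $F$ be the polynomial of degree $<n$ with $F(x_i)=0$ and $F(x_l)=w_l$ for $l\ne i$. Put $f_\zeta=\zeta Q+F$ and
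\[
\rho(\xi,\zeta)=\big(x_i+\xi,\ f_\zeta(x_i+\xi)\big).
\]
(A similar map serves as a meridian in \cite{FD26}.) Let $E$ be the set of pairs $(q,g)\in B^2\times G(B)/H^+(B)$ with $g(o)=\rho(q)$. The elementary matrices lift to $E$:
\begin{align*}
e_{12}(s)\big((\xi,\zeta),g\big)&=\big((\xi+s\zeta,\zeta),\ \eta_{f_\zeta,\,s/\prod_{l\ne i}w_l}\,g\big),\\
e_{21}(s)\big((\xi,\zeta),g\big)&=\big((\xi,\zeta+s\xi),\ \nu_{s/\chi'(x_i)}\,g\big).
\end{align*}
These maps are additive in $s$. Each remaining relator of $\St_2(B)$ fixes $q$, and multiplies $g$ by an automorphism which is polynomial in $s$ and trivial for $s=0$. By \eqref{Eq:H}, it acts trivially. We obtain an action of $\St_2(B)$ on $E$, which commutes with that of $\Pi(B)$. For the same reason, $e_{12}(B)$ acts trivially on the fibre of $E$ over $(1,0)$.

Let $\xi_0=-x_i$ and $\beta_\zeta=\big((\xi_0,\zeta),\nu_{f_\zeta(0)/\chi(0)}\big)\in E$. The element $\varepsilon=d(\xi_0)^{-1}\beta_0$ lies over $(1,0)$. We define the homomorphism $\mu\colon\mathcal S(B)\to\Pi(B)$ by $c\,\varepsilon=\varepsilon\,\mu(c)$, and put $\gamma_i(u,v,w)=\mu\{u,v\}$.

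It remains to compute $\varphi$. The elements
\[
s_1(\xi,\zeta)=e_{21}(\zeta/\xi)\,d(\xi),\qquad s_2(\xi,\zeta)=e_{12}(\xi/\zeta)\,\omega(-1/\zeta)
\]
are defined when $\xi$, respectively $\zeta$, is a unit, and they send $(1,0)$ to $(\xi,\zeta)$. We have $\beta_\zeta=s_1(\xi_0,\zeta)\varepsilon$. If both $\xi$ and $\zeta$ are units, then
\[
s_1^{-1}s_2=d(\xi)^{-1}e_{12}(-\xi/\zeta)\,d(\xi/\zeta)\,d(1/\zeta)^{-1}\in e_{12}(B)\cdot\{\xi,1/\zeta\}^{-1},
\]
so that $s_2\,\varepsilon=\{\zeta,\xi\}^{-1}s_1\,\varepsilon$. For $\xi=x-x_i$ and $\zeta=w_i$, this yields
\[
\big((\xi,\zeta),\sigma_w(\rho(\xi,\zeta))\big)=e_{12}(x/\zeta)\,\beta_\zeta=s_1(\xi,\zeta)\,\varepsilon\,\mu\Big(\frac{\{\zeta,\xi_0\}}{\{\zeta,\xi\}}\Big).
\]
We apply $e_{21}((a-1)\zeta/\xi)$, which acts through some $\nu_s$, and compare with the same formula for $a_iw$. With \eqref{Eq:Rel}, we find
\[
\varphi(x;w,a_iw)=\mu\Big(\frac{\{a\zeta,\xi_0\}\,\{\zeta,\xi\}}{\{\zeta,\xi_0\}\,\{a\zeta,\xi\}}\Big)=\mu\Big(\frac{\{a,\zeta\xi_0\}}{\{a,\zeta\xi\}}\Big).\qedhere
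\]
\end{proof}

\subsection{The Steinberg relation between different points}

Let $\lambda(a)\colon(X,Z)\mapsto(X,aZ)$. A \emph{dilatation} over $B$ is a one-parameter group $\tau=g\lambda g^{-1}$, with $g\in\G(B)$, whose fixed line contains $\Delta$ and $o$. Conjugation by $H(B)$ preserves the set of dilatations.

\begin{lem}\label{Lem:Dil}
Let $a,b\in B^*$ with $a+b=1$, and let $\tau,\tau'$ be dilatations. Then $\tau(a)$ and $\tau'(b)$ commute in $\Pi(B)$.
\end{lem}

\begin{proof}
Let $\kappa(S)=\tau(S)^{-1}\tau'(1-S)^{-1}\tau(S)\tau'(1-S)$. We choose coordinates in which $\tau=\lambda$. The maps $\tau'(1-S)^{\pm1}$ have the form $(X+SU,Z+SV)$, with $U,V$ defined over $B[S]_{1-S}$. Conjugation by $\lambda(S)$ turns such a map into
\[
\big(X+SU(X,SZ),\ Z+V(X,SZ)\big).
\]
So $\kappa^{\pm1}$ has no pole at $S=0$, and $\kappa(0)$ is a shear $(X,Z+q(X))$. By symmetry there is no pole at $S=1$. Hence $\kappa\in\Aut_2(B[S])$, and it fixes $\Delta$ and $o$.

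To see that $\kappa\in\G(B[S])$, we may assume that $B$ is local (Lemma~\ref{Lem:G}\,$iv)$). Then $\G(B)=P(B)\lambda(B^*)$, so $\tau'=\Psi(w)\lambda\Psi(w)^{-1}$ for a free family $\Psi$. The above computation, done with variables in place of $w$, exhibits $\kappa$ as a value of a free family.

Thus $\kappa(a)$ has the class of $\kappa(0)$. This class is trivial, because all the shears $(X,Z+Sq(X))$ fix $\Delta$ and $o$.
\end{proof}

A dilatation involves all the points at once. The next lemma allows us to single out one of them.

\begin{lem}\label{Lem:Const}
Put $\chi_i=\chi/(X-x_i)$. Suppose that $y\in\Pi(B[T]_{T-x_i})$ and $y'\in\Pi(B[T]_{\chi_i(T)})$ have the same image in $\Pi(B[T]_{\chi(T)})$. Then $y(x)=y(0)$ for each $x\in B$ with $x-x_i\in B^*$.
\end{lem}

\begin{proof}
By Lemma~\ref{Lem:Pole}, the class $y$ has a representative in $H(B[T])$.
\end{proof}

For $a\in B^*$, let $N_a\subset\Pi(B)$ be the normal subgroup generated by all $\gamma_i(a,v,w)$.

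\begin{prop}\label{Prop:Key}
Let $a,b\in B^*$ with $a+b=1$. Then the following hold:
\begin{enumerate}[$i)$]
\item Every element of $N_a$ commutes with every element of $N_b$.
\item The class $\gamma_i(a,v,w)$ does not change when $v$, or an entry of $w$, is multiplied by $b$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B'=B[T]_{\chi(T)}$. We first prove a claim: \emph{if $c\in B^*$, and $y\in\Pi(B)$ commutes in $\Pi(B')$ with $\tau(c)$ for each dilatation $\tau$ over $B'$, then $y$ commutes with each $\gamma_i(c,v,w)\in\Pi(B)$.}

Conjugation by $\lambda(c)$ replaces $f$ with $cf$ in \eqref{Eq:Sigma}. Taking $p=(T,0)$ and a representative $\sigma$ of $\sigma_w(p)$ of that form, we get
\[
\varphi(T;w,cw)=\big(\sigma^{-1}\lambda(c)\sigma\big)\,\lambda(c)^{-1}.
\]
As $\lambda$ fixes $p$, the group $\sigma^{-1}\lambda\sigma$ is a dilatation. So $y$ commutes with $\varphi(T;w,cw)$. Multiplying the entries of $w$ by $c$ one at a time, we can also write $\varphi(T;w,cw)=\Phi\Phi'$, where $\Phi=\varphi_i(T;w,c)$ and $\Phi'$ is a product of classes $\varphi_l$ with $l\ne i$. Hence
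\[
\Phi^{-1}y\,\Phi=\Phi'y\,\Phi'^{-1}\quad\text{in }\Pi(B').
\]
The left side is defined over $B[T]_{T-x_i}$ and the right side over $B[T]_{\chi_i(T)}$. Since $\Phi(0)=1$, Lemma~\ref{Lem:Const} shows that $y$ commutes with $\varphi_i(x;w,c)$ whenever $x-x_i\in B^*$. This gives the claim.

$i)$ By Lemma~\ref{Lem:Dil}, the claim applies to $c=a$ and $y=\tau'(b)$. So, over every domain, $N_a$ commutes with $\tau'(b)$ for all dilatations $\tau'$. We use this over $B'$, and apply the claim again, with $c=b$ and $y\in N_a$. As $N_a$ is normal, $i)$ follows.

$ii)$ For $v$, this is \eqref{Eq:St}. Let $l\ne i$. Computing $\varphi(T;w,a_ib_lw)$ in two ways gives
\[
\varphi_i(T;w,a)\,\varphi_l(T;a_iw,b)=\varphi_l(T;w,b)\,\varphi_i(T;b_lw,a).
\]
By $i)$, this can be rewritten as
\[
\varphi_i(T;w,a)^{-1}\varphi_i(T;b_lw,a)=\varphi_l(T;w,b)^{-1}\varphi_l(T;a_iw,b).
\]
Lemma~\ref{Lem:Const} yields $\varphi_i(x;w,a)=\varphi_i(x;b_lw,a)$ whenever $x-x_i\in B^*$.
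\end{proof}

\subsection{Congruent words}

A \emph{word} $W(u_1,\dots,u_r)$ is a product of letters $\gamma_i^{\pm1}$, each of which has its own variables. By functoriality, it is represented by an element of $H(\K[u_1^{\pm1},\dots,u_r^{\pm1}])$. Its poles may have high order. Nevertheless, we show that only the leading terms of its arguments matter.

\begin{prop}\label{Prop:Cong}
Let $O$ be a semi-local domain and let $\pi\ne0$ lie in its Jacobson radical. Put $K=O_\pi$ and $U=\pi^{\mathbb Z}O^*$. Let $W$ be a word, and let $u,u'\in U^r$ satisfy $u'_j/u_j\in1+\pi O$ for all $j$. Then $W(u)^{-1}W(u')$ lies in the image of $H(O)\to\Pi(K)$.
\end{prop}

\begin{proof}
For $h\in O$ and general $c\in\K^*$, we have $1-\pi h=(1-\pi c)(1-\pi h')$ with $h'\in O^*$. We may thus assume that $u'=a_ju$, where $a=1-b$ and $b\in\pi O^*$.

For a function $\alpha\colon U^r\to\Pi(K)$, put $D_j^c\alpha(u)=\alpha(u)^{-1}\alpha(c_ju)$. We say that $\alpha$ is \emph{good} if, for all $j$, $l$ and $u$,
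\begin{enumerate}[$1)$]
\item $D^a_j\alpha(u)\in N_a$ and $D^b_j\alpha(u)\in N_b$;
\item $D_j^a\alpha(b_lu)=D^a_j\alpha(u)$.
\end{enumerate}
It suffices to show that $W$ is good. Indeed, we can then multiply the entries of $u$ by powers of $b$, so as to bring them into $O^*$, without changing $D_j^aW(u)$.

Recall that $N_a$ and $N_b$ are normal and commute. Under $1)$, the identity
\[
D^a_j\alpha(u)\,D^b_l\alpha(a_ju)=D^b_l\alpha(u)\,D^a_j\alpha(b_lu)
\]
therefore shows that $2)$ is equivalent to $D_l^b\alpha(a_ju)=D_l^b\alpha(u)$. The formulas $D(\alpha\beta)=\beta^{-1}(D\alpha)\beta\cdot D\beta$ and $D(\alpha^{-1})=\alpha(D\alpha)^{-1}\alpha^{-1}$ show that the good functions form a group. So we only have to treat one letter $\gamma_i(u,v,w)$.

By \eqref{Eq:Rel}, its difference $D^c$ in the variable $u$ or $v$ is a product of classes $\gamma_i(c,M,w)^{\pm1}$, where the $M$ are Laurent monomials in $c,u,v$. With Proposition~\ref{Prop:Key}\,$ii)$, this gives $1)$ for these two variables, and $2)$ for each pair of variables which contains one of them.

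It remains to see that $w\mapsto\gamma_i(u,v,w)$ is good for fixed $u,v\in U$. Let $\theta\in U$ be such that $x=x_i(1-\theta)$ satisfies $\chi(x)\in K^*$. The differences of the function $w\mapsto\varphi(x;\mathbf1,w)$, where $\mathbf 1=(1,\dots,1)$, are the classes $\varphi_l(x;w,c)$. This function is thus good, by \eqref{Eq:Phi} and Proposition~\ref{Prop:Key}\,$ii)$. Hence so is
\[
w\mapsto\varphi(x;\mathbf1,w)^{-1}\varphi(x;\mathbf1,u_iw)=\varphi_i(x;w,u).
\]
Fixing $w_i=-v/x_i$, we find that $w\mapsto\gamma_i(u,v,w)\gamma_i(u,\theta v,w)^{-1}$ is good. The admissible elements $\theta$ include $\pi$, and also $c$ and $c\theta_0$ for any given $\theta_0\in O^*$ and general $c\in\K^*$. So they generate $U$. Since $\gamma_i(u,1,w)=1$, we are done.
\end{proof}

\section{A theorem of Horrocks type and the proof of Theorem~\ref{Thm:QS}}\label{Sec:QS}

Let $R$ be a local domain and let $A=R[T]$. A polynomial is \emph{unitary} if its leading coefficient is a unit. By Nakayama's lemma, two unitary polynomials are comaximal if and only if their reductions over the residue field are coprime. We argue by induction on the degrees of poles, as Milnor did for $K$-groups \cite{Mil70}. The following lemma is a variant of a factorisation due to Gabber (see \cite{Ker09}).

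\begin{lem}\label{Lem:Fact}
Let $\pi,f\in A$ be unitary, with $e=\deg\pi\ge1$. Each $u\in(A/\pi)^*$ is the class of a product $f_1f_2f_3$ of unitary polynomials of degree $e-1$, which are comaximal with each other and with $f$.
\end{lem}

\begin{proof}
The case $e=1$ is clear. Otherwise, it suffices to work over the residue field: we then lift $f_1,f_2$ and take for $f_3$ the remainder of $u/(f_1f_2)$. The polynomials of degree $<e$ which are invertible modulo $\pi$ form an algebraic group $V$, open in $\A^e$. For a polynomial $q\ne0$, those which have degree $e-1$ and are prime to $q$ form a dense open subset $V_q$.

As the field is infinite, we can choose $f_1\in V_f$ such that $u'=u/f_1\in V$ has degree $e-1$. For general $f_2\in V$, both $f_2$ and $f_3=u'/f_2$ lie in $V_{ff_1}$. They are moreover coprime, because their resultant in degrees $(e-1,e-1)$ does not vanish at $f_2=1$.
\end{proof}

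For any $m\ge2$, let $\Delta$ consist of the points $(x_l,0,\dots,0)$, let $o$ be the origin, and let $G$ be the pointwise stabiliser of $\Delta$ in $\G$. A point $p=(x,z)\in A\times A^{m-1}$ is disjoint from $\Delta$ if and only if the row $(\chi(x),z)$ is unimodular.

\begin{prop}\label{Prop:Horrocks}
Let $p=(x,z)\in A^m$ be disjoint from $\Delta$. If $p\in R^m$, then $p\in G(R)\,o$. If $x$ is unitary of positive degree, then $p\in G(A)\,o$.
\end{prop}

\begin{proof}
Suppose that $m\ge3$. The ring $R/\chi(x)$, respectively $A/\chi(x)$, is semi-local. So a product of elementary matrices, acting on the last $m-1$ coordinates, makes $z\equiv(1,0,\dots,0)$ modulo $\chi(x)$. The shears $Z_j\mapsto Z_j+s\chi(X)$ make $z=(1,0,\dots,0)$. Then $X\mapsto X-xZ_1$, followed by $Z_1\mapsto Z_1-\chi(X)/\chi(0)$, brings $p$ to $o$.

Suppose now that $m=2$. If $p\in R^2$, then $\chi(x)$ or $z$ is a unit and \eqref{Eq:Sigma} applies. Let $x$ be unitary of positive degree.

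For a unitary polynomial $\pi$ of positive degree, put $O(\pi)=(1+\pi A)^{-1}A$. This ring is semi-local, its radical contains $\pi$, and the polynomials comaximal with $\pi$ are invertible in it. Let $K(\pi)$ and $U(\pi)$ be as in Proposition~\ref{Prop:Cong}. A \emph{presentation} of $p$ consists of
\begin{enumerate}[$a)$]
\item pairwise comaximal unitary polynomials $\pi_1,\dots,\pi_s$ of positive degree;
\item elements $g\in G(A_{\pi_1\cdots\pi_s})$ and $g_j\in G(O(\pi_j))$, all sending $o$ to $p$, such that the class of $g^{-1}g_j$ in $\Pi(K(\pi_j))$ is the value of a word at elements of $U(\pi_j)$.
\end{enumerate}
We need a presentation with $s=0$.

A first presentation is given by $\pi_j=x-x_j$, a representative $g$ of $\sigma_{\mathbf1}(p)$, and the automorphism $g_j$ given by \eqref{Eq:Sigma} for the constant polynomial $f=z$. Indeed, $z$ is a unit of $O(\pi_j)$, and the class $\varphi(x;\mathbf1,z\mathbf1)$ of $g^{-1}g_j$ has the required form by Proposition~\ref{Prop:Symb}.

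Given a presentation with $s\ge1$, we now replace $\pi=\pi_1$ with finitely many polynomials of smaller degree. This can be repeated only finitely often, so it will conclude the proof.

Let $W(u)$ be the class of $g^{-1}g_1$. By Lemma~\ref{Lem:Fact}, each entry of $u$ is congruent, modulo $1+\pi O(\pi)$, to a power of $\pi$ times three unitary polynomials of degree $\deg\pi-1$. We choose all these new polynomials comaximal with each other and with all $\pi_j$. Let $\tilde u$ be the resulting tuple, and put $g'=g\,W(\tilde u)$. We add the non-constant new polynomials to the list. This gives a presentation with $g'$ in place of $g$:
\begin{itemize}
\item At each $\pi_j$, the class is multiplied by $W(\tilde u)^{-1}$, and the entries of $\tilde u$ lie in $U(\pi_j)$.
\item At a new polynomial $f$, we take $g\in G(O(f))$ as local element. The class is $W(\tilde u)^{-1}$, and the entries of $\tilde u$ lie in $U(f)$.
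\end{itemize}
The class at $\pi$ is now $W(\tilde u)^{-1}W(u)$. By Proposition~\ref{Prop:Cong}, it becomes trivial after multiplying $g_1$ by an element of $H(O(\pi))$.

Let $D$ be the product of the polynomials of the list other than $\pi$. There is $b\in1+\pi A$, divisible by $D$, such that $g_1\in G(A_b)$ and $g'^{-1}g_1\in H^+(A_{\pi b})$. Lemma~\ref{Lem:Pole}, applied to the ring $A_D$, provides $h\in H^+(A_{\pi D})$ with $g'h\in G(A_D)$. Replacing $g'$ with $g'h$ does not change the classes at the other polynomials. So we can drop $\pi$ from the list.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:QS}]
We prove more precisely that, for each field $F\supset\K$ and $A=F[t_1,\dots,t_d]$,
\begin{equation}\label{Eq:Trans}
\G(A)\text{ acts transitively on }\Conf_n(\A^m)(A).
\end{equation}
For one point, translations suffice. By induction on the number of points, it is enough to show that each $p=(x,z)\in A^m$ which is disjoint from $\Delta$ lies in $G(A)\,o$. We use induction on $d$.

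If $p$ is constant, Proposition~\ref{Prop:Horrocks} applies. Otherwise, after applying $X\mapsto X+Z_j$ if needed, $x$ is not constant. After a linear change of variables, $x$ is unitary in $T=t_d$ over $R=F[t_1,\dots,t_{d-1}]$. By Proposition~\ref{Prop:Horrocks}, both $p$ and $p|_{T=0}$ lie in $G(R_{\mathfrak m}[T])\,o$, for each $\mathfrak m$. Lemma~\ref{Lem:LocGlob}, applied to the collection $(\Delta,p)$, gives $p\in G(A)\,p|_{T=0}$. We conclude by induction.
\end{proof}

\section{Isotopy classes and the proof of Theorem~\ref{Thm:Oka}}\label{Sec:Oka}

We write $C(A)=\Conf_n(\A^m)(A)$, and fix $\p_0\in C(\K)$ on the first axis. An \emph{affine Nisnevich square} is given by an \'etale homomorphism $B\to A$ and an element $h\in B$ such that $B/h\simeq A/h$. Lemma~\ref{Lem:G}\,$iii)$ applies to such squares, and $C(B)=C(A)\times_{C(A_h)}C(B_h)$ by descent.

\subsection{Extension of isotopies}

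The next proposition follows the pattern of \cite{Roi79} and \cite{Lin81}. It implies Theorem~\ref{Thm:Oka}\,$i)$.

\begin{prop}\label{Prop:Lift}
Let $A$ be a smooth $\K$-algebra and let $\p\in C(A[T])$. Then $\p=g\,\p(0)$ for some $g\in\G(A[T])$ with $g(0)=\id$.
\end{prop}

\begin{proof}
The last condition is obtained on replacing $g$ with $g\,g(0)^{-1}$. We may assume that $A$ is a domain. By Lemma~\ref{Lem:LocGlob}, we may replace $A$ with one of its local rings, and it then suffices to show that $\p\in\G(A[T])\,\p_0$.

$a)$ Suppose that $A$ is a localisation of a polynomial ring $A_0$ over $\K$. By Proposition~\ref{Prop:Horrocks}, applied to one point after another, we may assume that $\p(0)=\p_0$. Choose $s\in A_0\cap A^*$ with $\p\in C((A_0)_s[T])$. For $N$ large, $\p(s^NT)$ has coefficients in $A_0$ and is congruent to $\p_0$ modulo $s$, so it lies in $C(A_0[T])$. We apply \eqref{Eq:Trans} and substitute $T/s^N$ for $T$.

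$b)$ In general, let $F$ be the fraction field of $A$. By \eqref{Eq:Trans}, $\p=g\,\p_0$ with $g\in\G(F[T])$. Now $\G(F[T])=P(F[T])\cdot\mathrm{diag}(1,\dots,1,F^*)$, and the second factor fixes $\p_0$. So we may take $g\in P(A_h[T])$ for some $h\ne0$, which we can assume not to be a unit.

We use Gabber's presentation lemma \cite[Theorem~3.1.1]{CHK97}. It gives a local ring $B$ of an affine space and an essentially \'etale local homomorphism $B\to A$, under which the reduced divisor $h=0$ maps isomorphically onto a divisor of $\Spec B$ and is the whole preimage of this divisor. Hence we may assume that $h\in B$ and $B/h\simeq A/h$. By Lemma~\ref{Lem:G}\,$iii)$, $g=g_1g_2$ with $g_1\in P(A[T])$ and $g_2\in P(B_h[T])$. Then $g_1^{-1}\p=g_2\p_0$ lies in $C(B[T])$, and $a)$ applies to it.
\end{proof}

\subsection{Excision}

Put $\G^+(A)=\{g(1)\mid g\in\G(A[S]),\ g(0)=\id\}$.

\begin{lem}\label{Lem:Nis}
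For an affine Nisnevich square of smooth $\K$-algebras, we have $\G^+(A_h)=\G^+(A)\cdot\G^+(B_h)$.
\end{lem}

\begin{proof}
Let $g\in\G(A_h[S])$ with $g(0)=\id$, and let $M$ be its differential at the origin. Gluing free modules by means of $M$ gives a projective $B[S]$-module, which is free modulo $S$. Projective modules over $B[S]$ are extended from $B$ \cite{Lin81}, so this one is free. This means that $M=M_1M_2$ with $M_1\in\GL_m(A[S])$ and $M_2\in\GL_m(B_h[S])$.

Now $M_1^{-1}gM_2^{-1}\in P(A_h[S])$. By Lemma~\ref{Lem:G}\,$iii)$, we get $g=g_1g_2$ with $g_1\in\G(A[S])$ and $g_2\in\G(B_h[S])$. Finally, $g=\big(g_1g_1(0)^{-1}\big)\big(g_2(0)^{-1}g_2\big)$.
\end{proof}

Let $A[\bullet]$ be the simplicial ring of functions on the algebraic simplices over $A$. We use the criterion of \cite[Proposition~2.1.3]{AHW18}. It says that $\Conf_n(\A^m)$ is $\A^1$-naive if the functor $A\mapsto C(A[\bullet])$ sends affine Nisnevich squares of smooth algebras to homotopy cartesian squares. This means that, for smooth $A$, the simplicial set $C(A[\bullet])$ computes the motivic mapping space from $\Spec A$ to $\Conf_n(\A^m)$.

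\begin{proof}[Proof of Theorem~\ref{Thm:Oka}\,$ii)$]
By Proposition~\ref{Prop:Lift}, $\pi_0C(A[\bullet])$ is the set of isotopy classes. So it suffices to check the criterion. Let $C_1,C_2,C_{12}$ be the values of $C$ on $A[\bullet]$, $B_h[\bullet]$, $A_h[\bullet]$, and let $\mathfrak G_1,\mathfrak G_2,\mathfrak G_{12}$ be the corresponding values of $\G^+$. The latter are connected simplicial groups.

Suppose that a map $Y\to Y'$ is equivariant under a simplicial group, and that each simplex of $Y'$ is a translate of a (degenerate) vertex. Then the map is trivial over each simplex. Its realisation is therefore a Serre fibration \cite[Chapter~VII]{GZ67}, and pull-backs along it are homotopy pull-backs. We call such a map a bundle.

Let $\mathfrak P$ be the simplicial group of paths in $\mathfrak G_{12}$ which start at the identity. It is contractible, and it maps onto $\mathfrak G_{12}$ by $\alpha\mapsto\alpha(1)$. Contracting a simplex linearly to a vertex and applying Proposition~\ref{Prop:Lift}, we see that each simplex of $C_{12}$ is a $\mathfrak G_{12}$-translate of a vertex. Hence $C_2\times\mathfrak P\to C_{12}$, $(\q,\alpha)\mapsto\alpha(1)\q$, is a bundle. So
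\[
Y=\{(\p,\q,\alpha)\in C_1\times C_2\times\mathfrak P\mid\p=\alpha(1)\q\}
\]
is the homotopy pull-back of $C_1\to C_{12}\leftarrow C_2$.

The projection $Y\to\mathfrak P$ is a pull-back of
\[
\{(\p,\q,g)\in C_1\times C_2\times\mathfrak G_{12}\mid\p=g\q\}\longrightarrow\mathfrak G_{12}.
\]
This map is equivariant under $\mathfrak G_1\times\mathfrak G_2$, which acts transitively on $\mathfrak G_{12}$ by Lemma~\ref{Lem:Nis}. Thus $Y\to\mathfrak P$ is a bundle over a contractible base. Its fibre over the constant path is $C(B[\bullet])$, so $C(B[\bullet])\to Y$ is a weak equivalence.
\end{proof}

For a set $\Delta\subset\A^2(\K)$ of $n$ points, let $\Mod(\Delta)$ be the group of automorphisms of $\A^2$ which fix $\Delta$ pointwise, modulo those joined to the identity by an $\A^1$-family of such automorphisms.

\begin{cor}\label{Cor:Braid}
There is an exact sequence, in which the map to $\K^*$ is the Jacobian:
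\[
\pi_1^{\A^1}(\SL_2)(\K)\to\pi_1^{\A^1}(\Conf_n(\A^2))(\K)\to\Mod(\Delta)\to\K^*\to1.
\]
\end{cor}

\begin{proof}
By Theorem~\ref{Thm:QS}, the orbit map $\Aut_2(\K[\bullet])\to C(\K[\bullet])$ is surjective, so it is a principal fibration. Scaling the translation part and using the family $g_S$ of Lemma~\ref{Lem:G}, we deform its total space onto $\GL_2(\K[\bullet])$. We take the homotopy sequence, and use the $\A^1$-naivety of $\Conf_n(\A^2)$ and of $\SL_2$ \cite{AHW18}.
\end{proof}

\section{Unions of lines and the proof of Theorem~\ref{Thm:Lines}}\label{Sec:Lines}

In this section $\K=\overline{\mathbb Q}$, $K=\K(y)$, and $O_v$ is the local ring of $\K[y]$ at $v\in\K$. We now define $H,H^+,\Pi$ using $\Aut_2$ instead of $\G$ (Remark~\ref{Rem:Aut}). We need the following known facts.
\begin{enumerate}[$1)$]
\item The map $\mathcal S(K)\to K_2(K)$ is bijective. Indeed, its kernel is the cube of the fundamental ideal of the Witt ring \cite{Sus87}, which vanishes by Tsen's theorem.
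\item $K_2(\K)=0$, as this group is torsion \cite{Gar71} and uniquely divisible \cite{BT73}. Hence the symbols $\{y-v,c\}$ give an isomorphism $K_2(K)\simeq\bigoplus_{v\in\K}\K^*$ \cite{Mil70}.
\item The Milnor group $K_2^M(\K[\epsilon]/\epsilon^N)$ vanishes. Indeed, it equals $K_2(\K[\epsilon]/\epsilon^N)$ \cite{vdK77}. By $2)$ and \cite{Blo75}, this is the group of absolute $1$-forms modulo exact forms, which is zero since $\Omega^1_{\K/\mathbb Z}=0$.
\end{enumerate}

Let $\p=(x,z)$ be a collection of $n\ge2$ points of the plane over $\K[y]$, written as a pair of $n$-tuples. A tuple is \emph{injective} if its entries are distinct. We assume that $x$ and $z$ are injective. We say that a homomorphism $\mu\colon K_2(K)\to\Pi(K)$ is a \emph{meridian} if there is $W\in H(K[a^{\pm1},b^{\pm1}])$ whose value at each $(a,b)\in(K^*)^2$ has class $\mu\{a,b\}$. The conjugates of a meridian are meridians.

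\begin{lem}\label{Lem:Small}
Let $\mu$ be a meridian, and let $s\in K_2(K)$ have trivial component at $v$. Then every conjugate of $\mu(s)$ lies in the image of $H(O_v)$.
\end{lem}

\begin{proof}
It suffices to treat $\mu(s)$. Replacing $W$ with $W(1,b)^{-1}W(a,b)$, we may assume that $W(1,b)=\id$. Then, for $N$ large, $W(a,b)\in H(O_v)$ for all $a\in1+(y-v)^NO_v$ and $b\in O_v^*$. The corresponding symbols $\{a,b\}$ generate the kernel of $K_2^M(O_v)\to K_2^M(O_v/(y-v)^N)$. By $3)$, they generate $K_2^M(O_v)$, and by $2)$, $s$ comes from this group.
\end{proof}

A \emph{move} replaces one member of a pair of injective tuples over $K$ with another injective tuple. By interpolation, it is realised by a shear over $K$. Two such shears differ by a shear which fixes the collection, hence by an element of the corresponding group $H^+$. So a closed chain of moves starting at $\p$ has a class in $\Pi(K)$.

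\begin{lem}\label{Lem:Loop}
The class of a closed chain of moves is a product of values of meridians.
\end{lem}

\begin{proof}
The pairs are the edges of a complete bipartite graph, and two consecutive moves which keep the same vertex compose to a single move. So the class is a product of conjugates of the classes of squares
\[
(x,z)\to(x',z)\to(x',z')\to(x,z')\to(x,z).
\]
Inserting general intermediate tuples, we may assume that $x$ and $x'$ differ in one entry only, say the last. After a translation, $x_n=0$.

We apply Section~\ref{Sec:Symb} over the field $K$, with $\Delta=\{(x_l,0)\mid l<n\}$. Put $w_l=z_n-z_l$, and choose $f\in K[X]$ with $f(x_l)=w_l$ for $l<n$ and $f(0)=f(x_n')=0$. Realise $(x,0)\to(x,z)\to(x',z)\to(x',0)$ by the shear $Z\mapsto Z+z_n-f(X)$, a shear $X\mapsto X+s\prod_{l<n}(Z-z_l)$, and the inverse of the first one. The composition is $\eta_{f,s}$, and represents $\sigma_w(x_n',0)$. The same holds for $z'$, with a tuple $w'$. Up to conjugation and inversion, the class of the square is thus $\varphi(x_n';w,w')$. We conclude by Proposition~\ref{Prop:Symb}.
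\end{proof}

\begin{prop}\label{Prop:Split}
Let $\Gamma$ be an affine nodal curve, and let $y\colon\Gamma\to\A^1$ be an isomorphism on each irreducible component. Any two closed embeddings $(x,y,z)$ and $(x',y,z')$ of $\Gamma$ into $\A^3$ differ by an element of $\Aut_2(\K[y])$.
\end{prop}

\begin{proof}
The case of one component is clear. Otherwise, the embeddings are collections $\p=(x,z)$ and $\p'=(x',z')$ over $\K[y]$. After general linear changes, the four tuples are injective.

Let $V\subset\K$ be finite. The fibres of $y$ consist of simple and double points. So, for general $c\in\K$, each of the functions $\bar x=x+cz$ and $\bar x'=x'+cz'$ is an injective tuple and embeds the fibres over $V$. Each of them therefore generates $\mathcal O(\Gamma)$ over the semi-local ring of $\K[y]$ at $V$. The chain
\[
(x,z)\to(\bar x,z)\to(\bar x,\bar x')\to(\bar x',\bar x')\to(\bar x',z')\to(x',z')
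\]
is thus realised by an automorphism $g_V$ which lies in $\Aut_2(O_v)$ for all $v\in V$.

Put $g=g_\emptyset$, and let $V$ be the set of poles of $g^{\pm1}$. By Lemma~\ref{Lem:Loop}, the class of $g^{-1}g_V$ is a product $\prod_j\mu_j(s_j)$. Write $s_j=s_j'+s_j''$, with $s_j'$ supported in $V$ and $s_j''$ supported outside $V$. Let $g'=gh$, where $h\in H(K)$ has class $\prod_j\mu_j(s_j')$. By Lemma~\ref{Lem:Small}, the class of $g'^{-1}g$ comes from $H(O_v)$ for $v\notin V$. The class of $g'^{-1}g_V$ is a product of conjugates of the $\mu_j(s_j'')$, so it comes from $H(O_v)$ for $v\in V$.

Hence, for each $v\in\K$, the coset $g'H^+(K)$ meets $\Aut_2(O_v)$. By Lemma~\ref{Lem:Pole}, we can remove the finitely many poles of $g'^{\pm1}$ one at a time, without creating new ones and without leaving this coset. We end with an element of $\Aut_2(\K[y])$ which sends $\p$ to $\p'$.
\end{proof}

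\begin{proof}[Proof of Theorem~\ref{Thm:Lines}]
The isomorphism gives two embeddings $(x,y,z)$ and $(x',y',z')$ of $\Gamma$, both affine on each line. After general linear changes, $y$ and $y'$ are isomorphisms on each line, and $(y,y')$ sends distinct lines onto distinct lines of the plane. The map $(y,y')$ is then finite, and is an embedding outside finitely many fibres, which consist of simple and double points. Choose $z''\in\mathcal O(\Gamma)$ which embeds these fibres. Then $(y',y,z'')$ is a closed embedding, which shares one coordinate with each of the given ones. We apply Proposition~\ref{Prop:Split} twice.
\end{proof}

\begin{thebibliography}{AFKKZ13}

\bibitem[AFKKZ13]{AFKKZ13} I. Arzhantsev, H. Flenner, S. Kaliman, F. Kutzschebauch, M. Zaidenberg, \emph{Flexible varieties and automorphism groups}, Duke Math. J. 162 (2013).

\bibitem[AHW18]{AHW18} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, II}, Geom. Topol. 22 (2018).

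\bibitem[BCW77]{BCW77} H. Bass, E. Connell, D. Wright, \emph{Locally polynomial algebras are symmetric algebras}, Invent. Math. 38 (1977).

\bibitem[BT73]{BT73} H. Bass, J. Tate, \emph{The Milnor ring of a global field}, Lecture Notes in Math. 342, Springer, 1973.

\bibitem[BS15]{BS15} J. Blanc, I. Stampfli, \emph{Automorphisms of the plane preserving a curve}, Algebr. Geom. 2 (2015).

\bibitem[Blo75]{Blo75} S. Bloch, \emph{$K_2$ of Artinian $\mathbb Q$-algebras, with application to algebraic cycles}, Comm. Algebra 3 (1975).

\bibitem[CHK97]{CHK97} J.-L. Colliot-Th\'el\`ene, R. Hoobler, B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. 16 (1997).

\bibitem[FD26]{FD26} A. Frolov, I. Dorofeev, \emph{On the motivic approach to the Abhyankar rectifiability problem and concrete rectifications}, arXiv:2610.38474.

\bibitem[GZ67]{GZ67} P. Gabriel, M. Zisman, \emph{Calculus of fractions and homotopy theory}, Springer, 1967.

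\bibitem[Gar71]{Gar71} H. Garland, \emph{A finiteness theorem for $K_2$ of a number field}, Ann. of Math. 94 (1971).

\bibitem[Hut22]{Hut22} K. Hutchinson, \emph{$\mathrm{GE}_2$-rings and a graph of unimodular rows}, J. Pure Appl. Algebra 226 (2022).

\bibitem[Kal91]{Kal91} S. Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$}, Proc. Amer. Math. Soc. 113 (1991).

\bibitem[Ker09]{Ker09} M. Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. 175 (2009).

\bibitem[KR17]{KR17} F. Kutzschebauch, A. Ramos-Peon, \emph{An Oka principle for a parametric infinite transitivity property}, J. Geom. Anal. 27 (2017).

\bibitem[Lin81]{Lin81} H. Lindel, \emph{On the Bass--Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. 65 (1981).

\bibitem[Mil70]{Mil70} J. Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970).

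\bibitem[Mor12]{Mor12} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[MV99]{MV99} F. Morel, V. Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem[Qui76]{Qui76} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976).

\bibitem[Roi79]{Roi79} M. Roitman, \emph{On projective modules over polynomial rings}, J. Algebra 58 (1979).

\bibitem[Sha92]{Sha92} A. Shastri, \emph{Polynomial representations of knots}, T\^ohoku Math. J. 44 (1992).

\bibitem[Sri91]{Sri91} V. Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. 289 (1991).

\bibitem[Sus76]{Sus76} A. Suslin, \emph{Projective modules over polynomial rings are free}, Dokl. Akad. Nauk SSSR 229 (1976).

\bibitem[Sus87]{Sus87} A. Suslin, \emph{Torsion in $K_2$ of fields}, $K$-Theory 1 (1987).

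\bibitem[vdK77]{vdK77} W. van der Kallen, \emph{The $K_2$ of rings with many units}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[WW26]{WW26} M. Wendt, T. Wittich, \emph{Algebraic knots and their universal $K^{MW}_2$-coverings}, arXiv:2607.17716.

\end{thebibliography}

\end{document}
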